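\documentclass{article}
\usepackage{amsthm,amsmath,amssymb,enumerate}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bi}{\bar\imath}
\newcommand{\bj}{\bar\jmath}
\newcommand{\dia}[1]{{\langle#1\rangle}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Symb}{Symb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{Slopes of the $U_p$ Operator Away from the Integer Weights}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
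Let $p$ be any prime and $N$ any tame level. We prove that the positive slopes of $U_p$ on overconvergent modular forms of weight $\kappa$ form a finite union of arithmetic progressions whenever $\kappa$ is not a limit of integer weights. No hypothesis on residual Galois representations is needed, and no larger open set of weights has this property. The eigenforms themselves recur periodically, to any given $p$-adic precision. As an explicit application, we extend the formulas of Kilford and McMurdy for $U_7$ to all characters of conductor $7^m$, $m\geq2$.
\end{abstract}

\section{Introduction}\label{Section:Intro}

Let $p$ be a prime and $N$ a positive integer prime to $p$. A \emph{weight} is a continuous character $\kappa:\Z_p^\times\to\C_p^\times$; if $N\leq2$ we require $\kappa(-1)=1$. Forms of weight $k$ whose character at $p$ is $\chi$ have weight $z^k\chi$ in this sense. Let $M_\kappa(N)$ be the space of overconvergent forms of weight $\kappa$ and tame level $\Gamma_1(N)$. Its \emph{slopes} are the valuations of the nonzero eigenvalues of $U_p$, where $v(p)=1$. Slopes, and terms of unions of progressions, are always counted with multiplicity.

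Kilford and McMurdy \cite{KM} found the slopes for $p=7$, $N=1$ and two families of weights $z^k\chi$ with $\chi$ of conductor $49$. They are $\frac16\lfloor 9i/7\rfloor$ in one family and $\frac16\lfloor(9i+6)/7\rfloor$ in the other. Each sequence is a finite union of arithmetic progressions, and it stays the same as the weight moves in the family. We determine the largest open set of weights on which slopes have this structure, for every $p$ and $N$.

Put $\gamma=1+p$ if $p$ is odd, $\gamma=5$ if $p=2$, and $w=\kappa(\gamma)-1$. For $k\in\Z$ let
$$\delta_k(\kappa)=v(\kappa(\gamma)-\gamma^k),$$
except that $\delta_k(\kappa)=0$ if $p=2$ and $\kappa(-1)\neq(-1)^k$. For an integer $r\geq1$, let $\Omega_r$ be the set of weights with $\delta_k(\kappa)<r$ for all $k$. Then $\Omega=\bigcup_r\Omega_r$ is the complement of the closure $\cZ$ of the integer weights $z^k$. For odd $p$, it is defined simply by $w\notin\Z_p$. If $\kappa\in\Omega$, then $\delta_k(\kappa)$ is periodic in $k$, and we write $\mu(\kappa)>0$ for its mean value. Our main result is the following.

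\begin{theorem}\label{Theorem:Main}
Let $p$ and $N$ be arbitrary.
\begin{enumerate}[(i)]
\item For every $r$ there is an integer $M$ such that, for all $\kappa\in\Omega_r$, the positive slopes of $M_\kappa(N)$ form a finite union of arithmetic progressions with common difference $(p-1)^2p^M\mu(\kappa)$.
\item The entire sequence of slopes is a locally constant function of $\kappa\in\Omega$.
\item For $\kappa$ in a dense $G_\delta$ subset of $\cZ$, the positive slopes do not form a finite union of arithmetic progressions.
\end{enumerate}
\end{theorem}

There are no exceptional terms in (i). The set $\Omega$ contains every $z^k\chi$ with $\chi$ of conductor at least $p^2$, and the consequence for classical forms is Theorem \ref{Theorem:Classical}. The periodicity of the slopes comes from a periodicity of the eigenforms.

\begin{theorem}\label{Theorem:Forms}
Let $\kappa\in\Omega$ and $0<\eps<1$. There are an integer $R\geq1$ and an element $Q\in\C_p^\times$ with the following property. The systems of Hecke eigenvalues of positive slope in $M_\kappa(N)$, with their algebraic multiplicities, can be listed as $f_1,f_2,\dots$ in order of slope so that, for all $i\geq1$,
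$$|a_n(f_{i+R})-a_n(f_i)|\leq\eps\quad\text{for all $n$ prime to $p$},\qquad\left|\frac{a_p(f_{i+R})}{Q\,a_p(f_i)}-1\right|\leq\eps,$$
and $f_{i+R}$ has the same tame character as $f_i$.
\end{theorem}

In particular, the positive slopes still form a finite union of progressions if we fix the tame character (for instance, by working on $\Gamma_0(N)$), or the residual representation. For $p=7$ the method gives explicit formulas, which contain \cite[Theorem 1.1]{KM}.

\begin{theorem}\label{Theorem:Seven}
Let $k,m\geq2$, and let $\psi$ be any primitive $\C_7$-valued character of conductor $7^m$ with $\psi(-1)=(-1)^k$. Put $b=0$, $6$ or $3$ according as $3^k\psi(3)$ reduces to $1$, $2$ or $4$ in $\mathbb F_7$. The slopes of $U_7$ on $S_k(\Gamma_0(7^m),\psi)$ are the numbers
$$\frac{1}{6\cdot7^{m-2}}\left\lfloor\frac{9i+b}{7}\right\rfloor,\qquad i\geq1,$$
that are smaller than $k-1$. Each occurs once, and $U_7$ is diagonalizable over $\Q_7(\psi)$.
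\end{theorem}

Earlier results on progressions of slopes are of two kinds. The first concerns weights near the boundary of weight space. Besides \cite{KM}, there are explicit formulas in tame level one for $p=2$, $3$ and $5$ \cite{BK,Roe,Kilford}. After the work of Wan, Xiao and Zhang \cite{WXZ}, Liu, Wan and Xiao \cite{LWX} split the eigencurve of a definite quaternion algebra into finite pieces over the annulus $0<v(w)<1$. They obtained progressions over a thinner annulus, which depends on the tame level and in general misses the characters of conductor $p^2$; see also \cite{BP-Fredholm}. Extensions to the Coleman--Mazur eigencurve are due to Ren and Zhao \cite{RZ} and to Diao and Yao \cite{DY}. The second kind rests on the ghost conjecture of Bergdall and Pollack \cite{BP-Ghost}, who showed that the slopes of their ghost series form progressions when $w\notin\Z_p$. Thus the shape of Theorem \ref{Theorem:Main}(i) is their prediction, for residual representations which are reducible at $p$. Liu, Truong, Xiao and Zhao \cite{LTXZ} proved that conjecture for $p\geq11$ and absolutely irreducible representations which are reducible and very generic at $p$, and Wang \cite{Wang} has treated non-generic representations for $p\geq11$. For representations which are irreducible at $p$, the ghost conjecture makes no prediction. Questions related to Theorem \ref{Theorem:Forms}, for $p=2$ and weight $0$, are discussed in \cite{Calegari}.

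Our approach starts as in \cite{LWX} and \cite{DY}. We write $U_p$ as a matrix on partial modular symbols, using the Mahler basis. We then bound its Newton polygon, and use Atkin--Lehner theory to see that the bound is attained at certain classical weights. The use of symmetries at classical weights to produce progressions is also found in \cite{LWX,BP-Fredholm}.

Two further ingredients take us beyond the boundary. First, we rescale the basis by products of the functions $\kappa(\gamma)-\gamma^k$ in place of powers of $w$. The resulting bound is sharp on all of $\Omega_r$, and it splits the eigencurve there into finite pieces, at explicit slopes which do not depend on $N$ (Theorem \ref{Theorem:Gaps}). Second, the traces of Hecke operators on these pieces lie in a compact ring of analytic functions. The theta operator compares them at infinitely many classical weights, and compactness spreads the comparison over $\Omega_r$. This argument gives no explicit bound for $M$. We also do not decide whether the progressions fail at \emph{every} point of $\cZ$.

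Theorem \ref{Theorem:Seven} is proved in Section \ref{Section:Seven}. Its only numerical input is the list of weight $2$ slopes in \cite[\S7]{KM}.

\section{Weight Space}\label{Section:Weights}

Fix a component $\cW$ of weight space. It is an open unit disk with coordinate $w$, and we put $\Lambda=\Z_p[[w]]$. From now on $\Omega_r$ means its intersection with $\cW$. For $i\in\Z$ let $\pi_i=1+w-\gamma^{i+2}$, except that $\pi_i=1$ if $p=2$ and $z^i\notin\cW$. Then $v(\pi_i(\kappa))=\delta_{i+2}(\kappa)$. At the zero of $\pi_i$, the character $\kappa z^{-2}$ agrees with $z^i$ on $1+p\Z_p$. Put
$$\rho_n=\pi_0\pi_1\cdots\pi_{n-1}\qquad(n\geq0).$$
Given $\kappa\in\Omega$, define a non-decreasing function $\alpha$ on $\Z$ by $\alpha(0)=0$ and $\alpha(i+1)-\alpha(i)=v(\pi_i(\kappa))$. So $\alpha(n)=v(\rho_n(\kappa))$ for $n\geq0$.

\begin{lemma}\label{Lemma:Alpha}
Let $\kappa\in\Omega_r$ and $\mu=\mu(\kappa)$. Then $\alpha(n)-\mu n$ has period $p^r$, and
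$$\tfrac{p-1}{p}\,\mu\leq1-p^{-r},\qquad\alpha(n')-\alpha(n)\leq\mu(n'-n)+r\quad(n\leq n').$$
\end{lemma}

\begin{proof}
We have $v(\gamma^i-\gamma^{i'})=v(2p)+v(i-i')$. So for real $s$ with $0\leq s<r$, the set of $i$ with $v(\pi_i(\kappa))>s$ is empty or is a single residue class. Its modulus is $p^{\lfloor s\rfloor}$ for odd $p$ and $2^{\max(1,\lfloor s\rfloor-1)}$ for $p=2$, and it divides $p^r$. The number of its elements in $[n,n')$ exceeds $n'-n$ times its density by at most $1$. Now integrate over $s$. For all $p$, the integral $\mu$ of the density is at most $1+p^{-1}+\dots+p^{1-r}$.
\end{proof}

Let $\cA_r$ be the ring of rigid-analytic functions on $\Omega_r$ which are defined over $\Q_p$ and bounded by $1$. The space $\Omega_r$ is connected. It is obtained from $\cW$ by removing finitely many disjoint closed disks $v(w-x)\geq r$, with centers $x$ in $\cZ$. By the Mittag-Leffler decomposition \cite[\S2.2]{FP}, the elements of $\cA_r$ are exactly the series
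\begin{equation}\label{Eq:ML}
a_0+\sum_{n\geq1}a_nw^n+\sum_x\sum_{n\geq1}a_{x,n}\left(\frac{p^r}{w-x}\right)^n
\end{equation}
with coefficients in $\Z_p$, and the coefficients are unique.

\begin{lemma}\label{Lemma:Functions}
\begin{enumerate}[(i)]
\item If $f\in\cA_r$, then $|f|=1$ everywhere or $|f|<1$ everywhere.
\item The set $\cA_r$ is equicontinuous at each point of $\Omega_r$.
\item Let $r\geq2$. Suppose that $f_1,f_2,\ldots\in\cA_r$ tend to $0$ at each point of a set which has an accumulation point in $\Omega_r$. Then $v(f_n(\kappa))/\mu(\kappa)\to\infty$ uniformly for $\kappa\in\Omega_{r-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The functions $w$ and $p^r/(w-x)$ are continuous, and have absolute value less than $1$ at each point of $\Omega_r$. So (i) and (ii) follow from \eqref{Eq:ML}.

For (iii), note that $\cA_r$ is compact for coefficientwise convergence, and that evaluation at a point is continuous. Every limit point of $(f_n)$ vanishes on the given set, so it is zero. Hence each coefficient of $f_n$ tends to $0$. On $\Omega_{r-1}$, each of $p$, $w$ and $p^r/(w-x)$ has valuation at least $\min(1,v(w))$. This is at least $\mu/2$, because $\mu\leq2$ always and $\mu\leq v(w)$ when $v(w)<1$.
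\end{proof}

For the rest of the paper, $(r,h)$ is a pair of one of the following two types:
$$\text{(a)}\quad r\geq2,\ h=p^{2r};\qquad\qquad\text{(b)}\quad p\text{ odd},\ r=h=1.$$
Type (b) is needed only in Section \ref{Section:Seven}. In that case $\mu=v(w)<1$ and $\alpha(n)=\mu n$. In both cases $\alpha(n)-\mu n$ has period $h$. The function
$$g=\rho_h^{\,p-1}$$
has no zeros on $\Omega_r$, and $v(g)=(p-1)h\mu$ there.

Call a character $\chi$ \emph{basic} if it is primitive of conductor $p^m$, where $m=2$ for odd $p$ and $m=3$ for $p=2$. For each $k\in\Z$ there is a basic $\chi$ with $z^k\chi\in\cW$. Every such weight lies in $\Omega_r$ and has $\mu=p^{2-m}/(p-1)$. So at these weights $v(g)$ is the integer
$$e=p^{2-m}h.$$

\section{Overconvergent Modular Forms}\label{Section:Forms}

We first list the known results that we use. For $N\geq5$, put $\Gamma=\Gamma_1(N)\cap\Gamma_0(p)$ and $d_N=[\mathrm{SL}_2(\Z):\Gamma]/12$, and let $c_N$ be the number of cusps of $\Gamma_1(N)$. The group $\Gamma$ is free of rank $d_N+1$, and its $2c_N$ cusps are regular.

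\begin{enumerate}[(A)]
\item \emph{Families} \cite{Coleman-Banach,CM,Buzzard}. There is a series $P_N\in\Lambda[[t]]$ which specializes at each $\kappa\in\cW$ to the entire series $\det(1-tU_p\mid M_\kappa(N))$. All Hecke eigenvalues are integral. Let $f$ be a unit on a connected affinoid open $Y\subseteq\cW$. Suppose that the number of slopes $<v(f(\kappa))$ and the number of slopes $\leq v(f(\kappa))$ are independent of $\kappa\in Y$. Then, by Weierstrass preparation and Riesz theory \cite[\S\S3--4]{Buzzard}, the corresponding sums of generalized eigenspaces are the fibers of finite projective $\cO(Y)$-modules with Hecke action.

\item \emph{Coleman's theorems} \cite{Coleman-Classical}. Let $k\geq2$ and let $\chi$ have finite order. Classical forms of weight $z^k\chi$ are overconvergent, and the part of $M_{z^k\chi}(N)$ of slope less than $k-1$ is classical. There is a map
$$\theta^{k-1}:M_{z^{2-k}\chi}(N)\to M_{z^k\chi}(N),$$
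defined by the Gauss--Manin connection, which is $(q\,d/dq)^{k-1}$ on $q$-expansions. It commutes with diamond operators and with traces between tame levels. Also $T_n\theta^{k-1}=n^{k-1}\theta^{k-1}T_n$ for all $n$, where $T_p=U_p$.

\item \emph{Classical forms} \cite[\S\S4.6--4.7]{Miyake}, \cite{CO}. Let $k\geq2$, let $\chi$ be primitive of conductor $p^m$ with $m\geq2$, and write $M_k(N,\chi)$ for the classical space $M_k(\Gamma_1(N)\cap\Gamma_0(p^m),\chi)$. The map $s\mapsto k-1-s$ takes its slopes to those of $M_k(N,\chi^{-1})$, and the same holds for cusp forms. Half of its Eisenstein series have slope $0$, and half have slope $k-1$. If $N\geq5$, then
$$\dim M_k(N,\chi)=\tfrac12(k-1)p^{m-1}d_N+c_N.$$
\end{enumerate}

It is convenient to record the Newton polygon by the function
$$\Sigma_N(\kappa,\sigma)=\sum_s\max(0,\sigma-s),$$
where $s$ runs over the slopes of $M_\kappa(N)$. If $P_N=\sum a_it^i$, then $-\Sigma_N(\kappa,\sigma)$ is the minimum of $v(a_i(\kappa))-i\sigma$. The first and last indices which attain this minimum are the numbers of slopes $<\sigma$ and $\leq\sigma$, respectively.

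\subsection{Partial Modular Symbols}

Assume that $N\geq5$. Following the idea of \cite[\S2]{DY}, we obtain a matrix for $U_p$ from modular symbols on a proper subset of the cusps. Let $\cC\subset\mathbb P^1(\Q)$ consist of the rational numbers with denominator prime to $N$. It is stable under $\Gamma$, and under the matrices $\beta_a=\left(\begin{smallmatrix}p&a\\0&1\end{smallmatrix}\right)$ and their inverses. Let $\Delta$ be the group of divisors of degree zero on $\cC$.

\begin{lemma}
The $\Z[\Gamma]$-module $\Delta$ is free of rank $d_N$.
\end{lemma}

\begin{proof}
The group $\Gamma$ is the fundamental group of a punctured surface, and the puncture $\infty$ is not in $\cC$. So for suitable representatives $x_1,\dots,x_n$ of $\Gamma\backslash\cC$, it is the free product of the stabilizers $\Gamma_{x_i}$ and a free group of rank $d_N+1-n$. Realize this by a connected graph of groups with vertex groups $\Gamma_{x_i}$ and with $d_N$ edges, all edge groups being trivial. The Bass--Serre tree has vertex set $\cC$ and $d_N$ free orbits of edges. The boundaries of its edges form a $\Z$-basis of $\Delta$.
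\end{proof}

Let $\cD$ be the module of $\Lambda$-valued measures on $\Z_p$, and let $\kappa$ denote for the moment the universal character with values in $\Lambda^\times$. An integer matrix $\beta=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ with $p\mid c$, $p\nmid d$ and $\det\beta\neq0$ acts on $\cD$ by
$$\int f\,d(\beta\nu)=\int\kappa(cz+d)(cz+d)^{-2}f(\beta z)\,d\nu.$$
On $\Symb(\cD)=\Hom_\Gamma(\Delta,\cD)\cong\cD^{d_N}$ we have the Hecke operator
$$(U\phi)(D)=\sum_{a=0}^{p-1}\beta_a\phi(\beta_a^{-1}D).$$
Identify $\cD$ with $\Lambda[[X]]$ by $\nu\mapsto\int(1+X)^zd\nu$. Then $\beta_aX^n=(1+X)^a\varphi^n$, where $\varphi=(1+X)^p-1$.

\begin{lemma}\label{Lemma:Divisible}
For $\beta\in\Gamma$ and $j<n$, the coefficient of $X^j$ in $\beta X^n$ is divisible in $\Lambda$ by $\rho_n/\rho_j$.
\end{lemma}

\begin{proof}
This coefficient is the $n$th finite difference at $0$ of the function
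$$\kappa(cz+d)(cz+d)^{-2}\binom{\beta z}{j}.$$
At the zero of $\pi_i$, for $j\leq i<n$, the function is a constant times $(cz+d)^i\binom{\beta z}{j}$. That is a polynomial of degree at most $i<n$, so the difference vanishes. The zeros of the $\pi_i$ are distinct, and the lemma follows.
\end{proof}

For any integer $i$, write $\bi=\lfloor i/p\rfloor$. Define integers $A_{ij}$, for $i,j\geq0$, by
\begin{equation}\label{Eq:A}
X^{i-p\bi}\varphi^{\bi}=\sum_{j\leq i}A_{ij}X^j.
\end{equation}
The matrix $A$ is lower triangular with $1$ on the diagonal. We have $\varphi=X^p(1+y)$, where $y$ is a combination of $X^{-1},\dots,X^{1-p}$ with coefficients in $p\Z$. Hence $v(A_{ij})\geq(i-j)/(p-1)$. As $v(A_{ij})$ is an integer, this gives
\begin{equation}\label{Eq:Crude}
v(A_{ij})\geq\bi-\bj.
\end{equation}
The same bound follows for $A^{-1}$.

We write the images of basis vectors as the rows of a matrix. Expressing $\beta_a^{-1}D$ in a basis of $\Delta$, we get $U=\sum_a\beta_aG_a$, where each $G_a$ is a square matrix over $\Z[\Gamma]$. Now expand each $(1+X)^a$ in powers of $X$. The matrix of $U$ in the powers of $X$ takes the form
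\begin{equation}\label{Eq:Factor}
U=G\cdot A^{\oplus d_N}.
\end{equation}
Here $G$ has $d_N\times d_N$ blocks, and the $(n,i)$ entry of a block is an integer combination of coefficients of $X^{\bi}$ in series $\beta X^n$ with $\beta\in\Gamma$. By Lemma \ref{Lemma:Divisible},
\begin{equation}\label{Eq:G}
\rho_n^{-1}G_{ni}\,\rho_{\bi}\in\Lambda\quad\text{in every block.}
\end{equation}
At least every second $\pi_i$ lies in the maximal ideal $(p,w)$. So by \eqref{Eq:Crude} and \eqref{Eq:G}, the $(n,j)$ entry of a block of $U$ has $(p,w)$-adic order at least $(n-j/p-1)/2$. Therefore the principal minors of a given size tend to $0$ as their largest index grows. Their sums define a series $C=\det(1-tU)\in\Lambda[[t]]$.

\begin{proposition}\label{Prop:Compare}
There are polynomials $E_1,E_2\in1+t\Z[t]$ of degree $c_N$, whose roots are roots of unity, such that $E_2^2\,C=E_1P_N^2$.
\end{proposition}

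\begin{proof}
Let $z^k\in\cW$ with $k\geq3$, and let $V_k$ be the dual of the space of polynomials of degree at most $k-2$. In weight $z^k$, the part of $U$ with indices at most $k-2$ is the matrix of $U$ on $\Symb(V_k)$. Hence each coefficient of
$$C(z^k,t)-\det(1-tU\mid\Symb(V_k))$$
tends to $0$ as $k\to\infty$. By (B), $P_N(z^k,t)\equiv\det(1-tU_p\mid M_k(\Gamma))\pmod{p^{k-1}}$. Take $E_1$ and $E_2$ from Lemma \ref{Lemma:Boundary} of the appendix. Then each coefficient of $E_2^2C-E_1P_N^2$ tends to $0$ at $z^k$. Every integer weight in $\cW$ is a limit of weights $z^k$ with $k\to\infty$. So these elements of $\Lambda$ have infinitely many zeros, and they vanish.
\end{proof}

\section{Explicit Estimates for the Matrix}\label{Section:Estimates}

All dependence on $N$ in \eqref{Eq:Factor}, apart from the number of blocks, is in $G$, and \eqref{Eq:G} is all we need to know about $G$. It remains to estimate the minors of a rescaling of $A$. Fix $\kappa\in\Omega_r$ and an integer $l\geq1$, and evaluate all functions at $\kappa$. Put
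$$n_0=plh,\qquad\sigma=l\,v(g)=\alpha(n_0)-\alpha(lh),\qquad B_{ij}=g^{-l}\rho_{\bi}^{-1}A_{ij}\,\rho_j.$$

\begin{proposition}\label{Prop:Minors}
Every minor of $B$ has valuation at least $-n_0\sigma/2$.
\end{proposition}

\begin{proof}
Separate the indices less than $n_0$ from the others, and write
$$B=\begin{pmatrix}B_-&0\\B_0&B_+\end{pmatrix}=\begin{pmatrix}1&0\\B_0B_-^{-1}&B_+\end{pmatrix}\begin{pmatrix}B_-&0\\0&1\end{pmatrix}.$$
We use the same notation for the blocks of $A$. Since $\alpha(n)-\mu n$ has period $h$, its sum over $0\leq n<n_0$ is $p$ times its sum over $0\leq n<lh$. Hence
$$v(\det B_-)=\sum_{0\leq n<n_0}\bigl(\alpha(n)-\alpha(\bar n)-\sigma\bigr)=\mu\sum_{0\leq n<n_0}(n-\bar n)-n_0\sigma=-\tfrac12n_0\sigma.$$
Each minor of $B_-$ is $\pm\det B_-$ times a minor of $B_-^{-1}$. So by the Cauchy--Binet formula, it is enough to show that $B_+$, $B_-^{-1}$ and $B_0B_-^{-1}$ are integral. By the periodicity of $\alpha(n)-\mu n$, this amounts to the following bounds for the entries in position $(n_0+i,n_0+j)$.
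\begin{center}
\begin{tabular}{c|c|c|c}
 & matrix & range & valuation at least\\ \hline
(1) & $A_+$ & $i\geq j\geq0$ & $\alpha(\bi)-\alpha(j)$\\
(2) & $A_-^{-1}$ & $0>i\geq j$ & $\alpha(i)-\alpha(\bj)$\\
(3) & $A_0A_-^{-1}$ & $i\geq0>j$ & $\alpha(\bi)-\alpha(\bj)$
\end{tabular}
\end{center}
By \eqref{Eq:Crude}, all these entries have valuation at least $\bi-\bj$. This settles type (b), since there $\alpha(n)=\mu n$ with $\mu<1$, and we have $j\geq\bj$ in (1) and $i\leq\bi$ in (2).

For type (a), we compare $A$ near the index $n_0$ with $A$ near the index $0$, where many entries vanish. Extend $A$ to all $i,j\in\Z$ by reading \eqref{Eq:A} in $\Z((X^{-1}))$. It is still lower unitriangular, so the entries of its inverse are given by finite sums. For $i\geq0$ we have $\varphi^{\bi}\in X^{\bi}\Z[X]$. For $i<0$ we have $X^i\in\varphi^i\Z[X]$, and this module is spanned by the series \eqref{Eq:A} with index at least $pi$. Therefore
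\begin{equation}\label{Eq:Vanish}
A_{ij}=0\ \text{ if $i\geq0$ and $j<\bi$},\qquad(A^{-1})_{ij}=0\ \text{ if $i<0$ and $\bj<i$}.
\end{equation}

Say that a lower triangular matrix has \emph{order at least $E$} if each $(i,j)$ entry has valuation at least $E+\mu(i-j)/p$. These lower bounds add when matrices are multiplied. By Lemma \ref{Lemma:Alpha}, $A$ and $A^{-1}$ have order at least $0$, and the matrix of multiplication by $y$ has order at least $p^{-r}$.

Put $\hat A_{ij}=A_{n_0+i,\,n_0+j}$. Since $\varphi^{lh}=X^{n_0}(1+y)^{lh}$, the matrix $\hat A$ is $A$ times the matrix of multiplication by $(1+y)^{lh}$. For $n\geq1$ write $v(n)=r+x$ with $x\in\Z$. Then $\binom{lh}{n}y^n$ has order at least
$$2r-v(n)+np^{-r}\geq r-x+p^x\geq r+1.$$
So $\hat A-A$ has order at least $r+1$, and so does $\hat A^{-1}-A^{-1}=\hat A^{-1}(A-\hat A)A^{-1}$. In the positions listed in \eqref{Eq:Vanish}, the entries of $\hat A$ and $\hat A^{-1}$, respectively, therefore have valuation at least
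\begin{equation}\label{Eq:Gain}
r+1+\mu(i-j)/p.
\end{equation}

We can now check the three bounds. In (1) there is nothing to prove if $j\geq\bi$. Otherwise \eqref{Eq:Gain} applies, and $i-j\geq p(\bi-j)$. In (2) there is nothing to prove if $\bj\geq i$. Otherwise \eqref{Eq:Gain} applies, and
$$i-j\geq i-(p-1)-p\bj\geq p(i-\bj)$$
because $i\leq-1$. In (3), the bound \eqref{Eq:Gain} holds for all entries of $A_0$, hence also for those of $A_0A_-^{-1}$. Here $i-j\geq p(\bi-\bj)-(p-1)$, and $\mu(p-1)/p\leq1$. Thus the three valuations are at least
$$r+\mu(\bi-j),\qquad r+\mu(i-\bj),\qquad r+\mu(\bi-\bj),$$
respectively. Lemma \ref{Lemma:Alpha} gives the required bounds.
\end{proof}

\begin{proposition}\label{Prop:Bound}
For $N\geq5$, $\kappa\in\Omega_r$ and $l\geq0$, we have
\begin{equation}\label{Eq:Bound}
\Sigma_N(\kappa,l\,v(g))\leq\tfrac14(plh\,d_N+2c_N)\,l\,v(g).
\end{equation}
Equality holds at $\kappa=z^{1+le}\chi$ for $\chi$ basic.
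\end{proposition}

\begin{proof}
Both sides vanish if $l=0$, so let $l\geq1$. Conjugate $g^{-l}U$ by the diagonal matrix with entries $\rho_n$, which does not change its principal minors. By \eqref{Eq:Factor} and \eqref{Eq:G}, the result is an integral matrix times $B^{\oplus d_N}$. The Cauchy--Binet expansions converge by \eqref{Eq:Crude}. So all coefficients of $C(\kappa,g^{-l}t)$ have valuation at least $-d_Nn_0\sigma/2$. Proposition \ref{Prop:Compare} now gives
$$c_N\sigma+2\Sigma_N(\kappa,\sigma)\leq2c_N\sigma+\tfrac12d_Nn_0\sigma,$$
which is \eqref{Eq:Bound}.

Let $k=1+le$. At the weights $z^k\chi^{\pm1}$ we have $\sigma=k-1$ and $n_0=(k-1)p^{m-1}$. Counting only classical forms and using (C), we get
$$\Sigma_N(z^k\chi,\sigma)+\Sigma_N(z^k\chi^{-1},\sigma)\geq\sigma\dim M_k(N,\chi)=\tfrac12(n_0d_N+2c_N)\sigma.$$
Since \eqref{Eq:Bound} holds on every component, it is an equality at both weights.
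\end{proof}

\section{Proof of the Main Theorem}\label{Section:Main}

The proof has three steps. We divide the spectrum into finite blocks which vary analytically over $\Omega_r$. We then show that the theta operator identifies different blocks at classical weights. Finally we extend this comparison to all weights.

\begin{theorem}\label{Theorem:Gaps}
For every $N$ and every $l\geq0$, the numbers of slopes of $M_\kappa(N)$ which are $<l\,v(g(\kappa))$ and $\leq l\,v(g(\kappa))$ are independent of $\kappa\in\Omega_r$. If $N\geq5$, then \eqref{Eq:Bound} is an equality on all of $\Omega_r$.
\end{theorem}

\begin{proof}
Choose a multiple $N'\geq5$ of $N$ which is prime to $p$, with $N'=N$ if $N\geq5$. Since $M_\kappa(N)\subseteq M_\kappa(N')$, the quotient $P_{N'}/P_N\in\Lambda[[t]]$ is entire at every weight. Write $P_N=\sum a_it^i$ and $P_{N'}/P_N=\sum b_jt^j$, and consider the analytic functions
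$$F_{ij}=\bigl(a_ib_j\,g^{-l(i+j)}\bigr)^4\,g^{l(plh\,d_{N'}+2c_{N'})}$$
on $\Omega_r$. By Gauss's lemma, $\min_{i,j}v(F_{ij}(\kappa))$ is four times the right side minus the left side of \eqref{Eq:Bound} in level $N'$. Hence $F_{ij}\in\cA_r$. By Lemma \ref{Lemma:Functions}(i), the set of pairs $(i,j)$ with $v(F_{ij}(\kappa))=0$ does not depend on $\kappa$. It is nonempty by the last part of Proposition \ref{Prop:Bound}, so \eqref{Eq:Bound} is always an equality in level $N'$. The first coordinates of these pairs are exactly the indices which minimize $v(a_i(\kappa))-il\,v(g(\kappa))$. The smallest and largest of them are the two numbers in the theorem.
\end{proof}

For $l\geq0$ and $\kappa\in\Omega_r$, let $\cS_l(\kappa)\subseteq M_\kappa(N)$ be the sum of the generalized eigenspaces whose slopes $s$ satisfy
$$l\,v(g(\kappa))<s\leq(l+1)\,v(g(\kappa)).$$
Let $u$ be the operator $g^{-l}U_p$ on this space. The valuations of its eigenvalues lie in $(0,v(g)]$. By Theorem \ref{Theorem:Gaps} and (A), the spaces $\cS_l(\kappa)$ are the fibers of a vector bundle $\cS_l$ on $\Omega_r$ with Hecke action.

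The next lemma is familiar from \cite{Coleman-Classical}. In our setting it follows by counting.

\begin{lemma}\label{Lemma:Theta}
Let $\chi$ be basic, $j\geq1$ and $s>0$. Then $\theta^{ej}$ maps the slope $s$ part of $M_{z^{1-ej}\chi}(N)$ isomorphically onto the slope $s+ej$ part of $M_{z^{1+ej}\chi}(N)$.
\end{lemma}

\begin{proof}
A form in the kernel has constant $q$-expansion, so it is fixed by $U_p$. Hence the map is injective. Suppose that $N\geq5$. The second difference in $l$ of the equality \eqref{Eq:Bound} shows that, in either weight and for every $l\geq1$,
$$\sum_{s'}\max(0,e-|s'-le|)=\tfrac12phe\,d_N,$$
where $s'$ runs over the slopes. Choose $l\geq1$ with $|s-le|<e$. Compare the sum for $l$ in weight $z^{1-ej}\chi$ with the sum for $l+j$ in weight $z^{1+ej}\chi$. By injectivity, the nonzero terms of the first occur in the second. The sums are equal, so the slopes $s$ and $s+ej$ have the same multiplicity. For $N<5$, find a preimage in a larger tame level and take its normalized trace.
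\end{proof}

Taking $j=p-1$, we see that $\cS_{l+p-1}$ and $\cS_l$ have the same rank. So all these ranks are bounded by some integer $D$.

Let $H=T_n\dia{a}u^i$, where $p\nmid n$, $a\in(\Z/N\Z)^\times$ and $i\geq0$. Let $b\geq1$. The eigenvalues of $H$ are integral, so the function
$$\tau_l(\kappa)=\tr\bigl(\textstyle\bigwedge^bH\bigm|\bigwedge^b\cS_l(\kappa)\bigr)$$
belongs to $\cA_r$.

\begin{proposition}\label{Prop:Traces}
Suppose that $(r,h)$ is of type (a), and put $J=(p-1)p^M$. Then
$$v\bigl(\tau_{l+J}(\kappa)-\tau_l(\kappa)\bigr)/\mu(\kappa)\to\infty\qquad\text{as }M\to\infty,$$
uniformly in $\kappa\in\Omega_{r-1}$, $l\geq0$, $H$ and $b$.
\end{proposition}

\begin{proof}
Choose a basic $\chi$ with $z\chi\in\cW$. For $j\in(p-1)\Z$, the weight $\kappa_j=z^{1+ej}\chi$ lies in $\Omega_r$. The element $\xi_j=g(\kappa_j)/p^e$ is a unit of $\Z_p[\chi]$, a ring with residue field $\mathbb F_p$. For $l\geq\max(0,j)$ we have
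\begin{equation}\label{Eq:Reflect}
\tau_l(\kappa_j)=n^{ejb}\bigl(\xi_{-j}^{\,l-j}\,\xi_j^{-l}\bigr)^{ib}\,\tau_{l-j}(\kappa_{-j}).
\end{equation}
For $j>0$ this expresses the isomorphism $\theta^{ej}:\cS_{l-j}(\kappa_{-j})\to\cS_l(\kappa_j)$ of Lemma \ref{Lemma:Theta}. For $j<0$ it is the identity for the pair $(l-j,-j)$ read backwards, and for $j=0$ it is trivial.

Fix $j\leq0$, and compare \eqref{Eq:Reflect} for the pairs $(l,j)$ and $(l+J,j+J)$. The same function $\tau_{l-j}$ appears on both right sides. The ratio of the two unit factors is
$$n^{eJb}\Bigl((\xi_{-j-J}/\xi_{-j})^{l-j}\,(\xi_j/\xi_{j+J})^{l}\,\xi_{j+J}^{-J}\Bigr)^{ib}.$$
As $M\to\infty$ we have $\kappa_{\pm(j+J)}\to\kappa_{\pm j}$, and $x^J\to1$ uniformly on $\Z_p[\chi]^\times$. An integer power of a unit is at least as close to $1$ as the unit itself. So the ratio tends to $1$ uniformly in $l$, $H$ and $b$. Using Lemma \ref{Lemma:Functions}(ii) at $\kappa_j$ and $\kappa_{-j}$, we conclude that
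$$\tau_{l+J}(\kappa_j)-\tau_l(\kappa_j)\to0,$$
again uniformly in $l$, $H$ and $b$.

The weights $\kappa_j$ with $j\leq0$ accumulate at $\kappa_0$. For each $M$, make an arbitrary choice of $l$, $H$ and $b$, and apply Lemma \ref{Lemma:Functions}(iii) to the resulting sequence $\tau_{l+J}-\tau_l$. Since the choices were arbitrary, the convergence is uniform in them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Theorem:Main}]
We prove (i) and (ii) on $\Omega_{r-1}$, for any pair $(r,h)$ of type (a). The characteristic polynomial of $u$ on $\cS_l(\kappa)$ is monic and integral, and its constant term has valuation at most $Dv(g)=D(p-1)h\mu(\kappa)$. Its Newton polygon is therefore unchanged if we alter the coefficients by elements of larger valuation. Apply Proposition \ref{Prop:Traces} with $H=u$. For all large $M$, all $l\geq0$ and all $\kappa\in\Omega_{r-1}$, the slopes in $\cS_{l+J}(\kappa)$ are those in $\cS_l(\kappa)$ increased by
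$$Jv(g)=(p-1)^2p^{M+2r}\mu(\kappa).$$
There are finitely many components, so this proves (i). The initial terms of the progressions are the slopes in $\cS_0(\kappa),\dots,\cS_{J-1}(\kappa)$. These finitely many slopes are locally constant in $\kappa$, as are $\mu(\kappa)$ and the multiplicity of slope $0$. This proves (ii).

For (iii), let $O_n$ be the set of $\kappa\in\cZ$ for which some positive slope has multiplicity at least $n$. It is open in $\cZ$, because the multiplicity of any one slope is locally constant. The $p$-new cusp forms of weight $k$ on $\Gamma_1(N)\cap\Gamma_0(p)$ all have slope $(k-2)/2$. Their number tends to infinity with $k$, where $k$ is even if $N\leq2$. So $O_n$ contains all large integer weights, and it is dense. By Baire's theorem, $\bigcap_nO_n$ is a dense $G_\delta$ set. At its points the multiplicities are unbounded, which is impossible for a finite union of progressions.
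\end{proof}

\begin{proof}[Proof of Theorem \ref{Theorem:Forms}]
Choose $(r,h)$ of type (a) with $\kappa\in\Omega_{r-1}$. Let $\mathbb T$ be the commutative $\cO_{\C_p}$-algebra generated by $u$, the $T_n$ with $p\nmid n$, and the $\dia a$, acting on $\bigoplus_l\cS_l(\kappa)$. It is spanned by the operators $H$ above. Each system of eigenvalues gives a character $\lambda:\mathbb T\to\cO_{\C_p}$. Take $0<\eps'\leq\eps|g(\kappa)|$, smaller than the distance between any two distinct values of Dirichlet characters modulo $N$. Call two characters of $\mathbb T$ \emph{close} if they differ by at most $\eps'$ on all of $\mathbb T$.

By Newton's identities and the continuity of roots, there is an $\eta>0$ with the following property: two lists of the same length $\leq D$ in $\cO_{\C_p}$, whose power sums differ by at most $\eta$, can be matched to within $\eps'$. By Proposition \ref{Prop:Traces} with $b=1$, we can choose $J$ so that the traces of any element of $\mathbb T$ on $\cS_l(\kappa)$ and $\cS_{l+J}(\kappa)$ differ by at most $\eta$, for all $l$.

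Fix $l$, and consider the finitely many characters which occur in these two spaces. For each pair which is not close, choose an element of $\mathbb T$ on which the two differ by more than $\eps'$. The residue field of $\C_p$ is infinite, so some $\cO_{\C_p}$-linear combination $T$ of these elements has this property for all such pairs at once. Match the eigenvalues of $T$ on the two spaces to within $\eps'$. This matches each character $\lambda$ of $\cS_l(\kappa)$ with a close character $\lambda'$ of $\cS_{l+J}(\kappa)$. Since $|\lambda(u)|\geq|g(\kappa)|$, we have $|\lambda'(u)/\lambda(u)-1|\leq\eps$. In particular, the matching preserves the order of the slopes. Now take $Q=g(\kappa)^J$ and $R=\sum_{l<J}\dim\cS_l(\kappa)$. List the first $R$ systems in order of slope, and continue the list by the matchings.
\end{proof}

For classical forms we obtain the following.

\begin{theorem}\label{Theorem:Classical}
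Let $\chi$ be primitive of conductor $p^m$, where $m\geq2$. There is an integer $K\geq1$ such that, for every $k\geq2$, the slopes of $S_k(\Gamma_1(N)\cap\Gamma_0(p^m),\chi)$ in the interval $(0,k-1)$ are the terms below $k-1$ of a finite union of arithmetic progressions which depends only on $k$ modulo $K$.
\end{theorem}

\begin{proof}
The closure of $\{z^k\chi:k\in\Z\}$ is a compact subset of $\Omega$. So by Theorem \ref{Theorem:Main}(ii), the slopes in weight $z^k\chi$ depend only on $k$ modulo some $K$. Now apply Theorem \ref{Theorem:Main}(i), together with (B) and (C).
\end{proof}

\section{Explicit Slopes when $p=7$}\label{Section:Seven}

Let $p=7$, $N=1$ and $r=h=1$, so that $v(g)=6v(w)$ and $e=1$. For even $a$ modulo $6$, let $\cW_a$ be the component containing $z^a$. Consider the three lists
$$L_0=(1,2,3,5),\qquad L_2=(2,3,4),\qquad L_4=(1,3,4,5).$$
For each $a$ there is a character $\chi_a$ of conductor $49$ such that $z^2\chi_a\in\cW_a$ and the slopes of $S_2(\Gamma_0(49),\chi_a)$ are $\frac16L_a$. For $a=0$ and $a=2$ this is the computation in \cite[\S7]{KM}, where the characters are called $\chi^8$ over $K_1$ and $\chi^{-6}$ over $K_2$. For $a=4$ we take $\chi_4=\chi_0^{-1}$ and use (C).

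Let $\cS_l^\circ(\kappa)$ be the part of $\cS_l(\kappa)$ of slope less than $(l+1)v(g)$. By Theorem \ref{Theorem:Gaps}, these spaces also form a vector bundle on $\Omega_1$. Let $L(l,\kappa)$ be the list of the valuations of the eigenvalues of $u$ on $\cS_l^\circ(\kappa)$, divided by $v(w)$.

\begin{lemma}\label{Lemma:Spread}
Suppose that $L(l,\kappa_0)$ is one of the three lists above, for some $\kappa_0$ with $v(w)=1/6$. Then $L(l,\kappa)=L(l,\kappa_0)$ for all $\kappa$ in the same component with $v(w)<1/5$.
\end{lemma}

\begin{proof}
Since $7=w\cdot(7/w)$, we see from \eqref{Eq:ML} that every $f\in\cA_1$ can be written as
$$f=\sum_{n\geq0}t_nw^n+(7/w)f',\qquad f'\in\cA_1,$$
where each $t_n\in\Z_7$ is zero or a unit. If $v(w)<1/5$, then $v(7/w)>4v(w)$. So if $v(f)/v(w)\leq4$ at $\kappa_0$, this ratio is constant on the region $v(w)<1/5$.

Let $n\in\{3,4\}$ be the rank of $\cS_l^\circ$. Let $f_1,\dots,f_n\in\cA_1$ be the elementary symmetric functions of the eigenvalues of $u$. It suffices to show that each $v(f_i)/v(w)$ is constant on the region. The function $f_n$ has no zeros on the annulus $\Omega_1$, so $v(f_n)$ is an affine function of $v(w)$. It lies between $0$ and $6n\,v(w)$, so it is proportional to $v(w)$. Next, $f^*=\tr(gu^{-1})$ lies in $\cA_1$, and $f_{n-1}=f_nf^*/g$. If $n=4$, the ratios at $\kappa_0$ for $f_1$, $f_2$, $f^*$ are $1,3,1$ or $1,4,1$. If $n=3$, the ratios for $f_1$ and $f^*$ are both $2$. So the first paragraph applies to all the remaining functions.
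\end{proof}

\begin{theorem}\label{Theorem:SevenOverconvergent}
Let $\kappa\in\cW_a$ with $v(w)<1/5$. Put $b=0,6,3$ for $a=0,2,4$, respectively. The slopes of $M_\kappa(1)$ are $v(w)\lfloor(9i+b)/7\rfloor$ for $i\geq0$, each with multiplicity one.
\end{theorem}

\begin{proof}
By (B) and (C), we have $L(0,z^2\chi_a)=L_a$, and slope $0$ has multiplicity one in weight $z^2\chi_a$. By Lemma \ref{Lemma:Spread} and Theorem \ref{Theorem:Gaps}, both statements hold at every $\kappa\in\cW_a$ with $v(w)<1/5$.

Given $l\geq1$, choose a basic $\chi$ with $z^{1+l}\chi\in\cW_a$. Then $z^{1-l}\chi\in\cW_{a-2l}$, so Lemma \ref{Lemma:Theta} gives $L(l,z^{1+l}\chi)=L_{a-2l}$. By Lemma \ref{Lemma:Spread}, $L(l,\kappa)=L_{a-2l}$. In the same way, Lemma \ref{Lemma:Theta} and Theorem \ref{Theorem:Gaps} show that the slope $6(l+1)v(w)$ has multiplicity $\nu_{a-2l}$ for $l\geq0$, where $\nu_a$ is the multiplicity of slope $1$ in weight $z^2\chi_a$.

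There is an Eisenstein series of slope $1$ in that weight, so $\nu_a\geq1$. For $\chi$ of conductor $49$ with $\chi(-1)=(-1)^k$, the number of slopes below $k-1$ in weight $z^k\chi$ is $(11+\nu_0+\nu_2+\nu_4)k/3+O(1)$. By (B), it is at most $\dim M_k(\Gamma_0(49),\chi)=14k/3+O(1)$. Hence every $\nu_a$ equals $1$. The positive slopes, divided by $v(w)$, are therefore the following numbers and their translates by positive multiples of $18$:
\begin{align*}
a=0:&\quad1,2,3,5,6,7,9,10,11,12,14,15,16,18,\\
a=2:&\quad2,3,4,6,7,8,9,11,12,13,15,16,17,18,\\
a=4:&\quad1,3,4,5,6,8,9,10,12,13,14,15,17,18.
\end{align*}
These rows are the values of $\lfloor(9i+b)/7\rfloor$ for $1\leq i\leq14$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Theorem:Seven}]
The weight $z^k\psi$ has $v(w)=1/(6\cdot7^{m-2})<1/5$, and it lies in $\cW_a$ when $3^k\psi(3)$ reduces to $3^a$. By Theorem \ref{Theorem:SevenOverconvergent}, its only form of slope $0$ is the Eisenstein series. The same holds for $\psi^{-1}$. So by (C), all slopes of classical cusp forms lie in $(0,k-1)$. By (B) and (C), every overconvergent slope in this interval comes from a classical cusp form. The slopes are distinct, so the characteristic polynomial of $U_7$ splits into distinct linear factors over $\Q_7(\psi)$.
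\end{proof}

\appendix

\section{Boundary Terms for Partial Modular Symbols}

Here we supply the classical computation used in Proposition \ref{Prop:Compare}. Let $N\geq5$ and $k\geq3$, and put $F_k(t)=\det(1-tU_p\mid S_k(\Gamma))\in\Z[t]$.

\begin{lemma}\label{Lemma:Boundary}
There are polynomials $E_1,E_2\in1+t\Z[t]$ of degree $c_N$, depending on $k$ only through its parity, whose roots are roots of unity, such that modulo $p^{k-2}$
$$\det(1-tU\mid\Symb(V_k))\equiv E_1F_k^2,\qquad\det(1-tU_p\mid M_k(\Gamma))\equiv E_2F_k.$$
\end{lemma}

\begin{proof}
The spaces are defined over $\Q$, so we may compute over $\C$. The sequence $0\to\Delta\to\Z[\cC]\to\Z\to0$ gives an exact sequence
$$0\to\Hom_\Gamma(\Z[\cC],V_k)\to\Symb(V_k)\to H^1(\Gamma,V_k)\to\bigoplus_{x\in\Gamma\backslash\cC}H^1(\Gamma_x,V_k).$$
The Eichler--Shimura isomorphism identifies $H^1(\Gamma,V_k)$ with $M_k(\Gamma)\oplus\overline{S_k(\Gamma)}$, and $U$ with $U_p$. The kernel of the last map is the sum of $\overline{S_k(\Gamma)}$ and the space of forms vanishing at the cusps in $\cC$. So $\Symb(V_k)$ is built from $S_k(\Gamma)$, its conjugate, the space $\Hom_\Gamma(\Z[\cC],V_k)$, and the space of constant terms at the cusps outside $\cC$. The first two contribute $F_k^2$.

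The last two are spaces of $\Gamma$-invariant functions $f$ on primitive vectors $(x,y)\in\Z^2$, with $f(-x,-y)=(-1)^kf(x,y)$. They are supported on $x/y\in\cC$ and on $x/y\notin\cC$, respectively. The orbit of $(x,y)$ is determined by $y$ modulo $N$, by $x$ modulo $\gcd(y,N)$, and by whether $p$ divides $y$. Suppose that $c'$ of the cusps of $\Gamma_1(N)$ lie in $\cC$. When $p\nmid y$, put $x'=(x-ay)/p$, where $0\leq a<p$ and $x\equiv ay\pmod p$.

In the first space, $f$ gives the map which sends $x/y$ to the functional $\Phi\mapsto f(x,y)y^{k-2}\Phi(x/y)$. The cusp $\beta_a^{-1}(x/y)$ has denominator $py$, unless it is $x'/y$. So the matrix of $U$ is integral, and modulo $p^{k-2}$ it is given by
$$(Uf)(x,y)\equiv\begin{cases}f(x',y)=f(x,y),&\text{if }p\nmid y,\\0,&\text{if }p\mid y.\end{cases}$$
This space contributes $(1-t)^{c'}$.

On constant terms, for $p\mid y$ we have
$$(U_pf)(x,y)=\tfrac1p\sum_{a=0}^{p-1}f(x-ay,py)=f(x,py).$$
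Thus $U_p$ acts on the values at these cusps by a signed permutation matrix, of size $c_N-c'$, which depends only on the parity of $k$. If $f$ vanishes whenever $p\mid y$, then $(U_pf)(x,y)=p^{k-1}f(x',y)$ for $p\nmid y$. This proves the first congruence. The same computation of constant terms, now at all cusps, proves the second.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BP-Fredholm} J. Bergdall and R. Pollack, \emph{Arithmetic properties of Fredholm series for $p$-adic modular forms}, Proc. London Math. Soc. 113 (2016).

\bibitem{BP-Ghost} J. Bergdall and R. Pollack, \emph{Slopes of modular forms and the ghost conjecture}, arXiv:1611.03804; part II, arXiv:1710.01572.

\bibitem{Buzzard} K. Buzzard, \emph{Eigenvarieties}, in $L$-functions and Galois Representations, Cambridge Univ. Press, 2007.

\bibitem{BK} K. Buzzard and L. J. P. Kilford, \emph{The $2$-adic eigencurve at the boundary of weight space}, Compositio Math. 141 (2005).

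\bibitem{Calegari} F. Calegari, \emph{Congruences between modular forms}, Arizona Winter School notes, 2013.

\bibitem{CO} H. Cohen and J. Oesterl\'e, \emph{Dimensions des espaces de formes modulaires}, Lecture Notes in Math. 627, Springer, 1977.

\bibitem{Coleman-Classical} R. Coleman, \emph{Classical and overconvergent modular forms}, Invent. Math. 124 (1996); \emph{Classical and overconvergent modular forms of higher level}, J. Th\'eor. Nombres Bordeaux 9 (1997).

\bibitem{Coleman-Banach} R. Coleman, \emph{$p$-adic Banach spaces and families of modular forms}, Invent. Math. 127 (1997).

\bibitem{CM} R. Coleman and B. Mazur, \emph{The eigencurve}, in Galois Representations in Arithmetic Algebraic Geometry, Cambridge Univ. Press, 1998.

\bibitem{DY} H. Diao and Z. Yao, \emph{The halo conjecture for $\mathrm{GL}_2$}, arXiv:2302.07987.

\bibitem{FP} J. Fresnel and M. van der Put, \emph{Rigid Analytic Geometry and Its Applications}, Birkh\"auser, 2004.

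\bibitem{Kilford} L. J. P. Kilford, \emph{On the slopes of the $U_5$ operator acting on overconvergent modular forms}, arXiv:math/0606363.

\bibitem{KM} L. J. P. Kilford and K. McMurdy, \emph{Slopes of the $U_7$ operator acting on a space of overconvergent modular forms}, arXiv:1110.6801.

\bibitem{LTXZ} R. Liu, N. X. Truong, L. Xiao and B. Zhao, \emph{Slopes of modular forms and geometry of eigencurves}, arXiv:2302.07697.

\bibitem{LWX} R. Liu, D. Wan and L. Xiao, \emph{The eigencurve over the boundary of weight space}, Duke Math. J. 166 (2017).

\bibitem{Miyake} T. Miyake, \emph{Modular Forms}, Springer, 1989.

\bibitem{RZ} R. Ren and B. Zhao, \emph{Spectral halo for Hilbert modular forms}, arXiv:2005.14267.

\bibitem{Roe} D. Roe, \emph{The $3$-adic eigencurve at the boundary of weight space}, Int. J. Number Theory 10 (2014).

\bibitem{WXZ} D. Wan, L. Xiao and J. Zhang, \emph{Slopes of eigencurves over boundary disks}, arXiv:1407.0279.

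\bibitem{Wang} L. Wang, \emph{The local and global ghost theorems in the non-generic case}, arXiv:2609.16714.

\end{thebibliography}

\end{document}
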